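\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title[Length gaps of convex billiards]
{Gaps in the length spectrum and analyticity of convex billiard tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply a Lyapunov--Schmidt reduction in weighted Fourier spaces to the periodic billiard orbits that go once around a strictly convex plane domain. The spread $\gamma_n$ of the lengths of such orbits with $n$ reflections measures the smoothness of the boundary, just as the spectral gaps of a Hill operator measure the smoothness of its potential. In particular, a $C^6$ boundary of positive curvature is real analytic if and only if $\gamma_n$ decays exponentially. It follows that the marked length spectrum decides whether a table is analytic, and that a smooth drum with the Dirichlet spectrum of a nearly circular analytic drum is itself analytic.
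\end{abstract}

\maketitle

\section*{Content}
\begin{enumerate}
\item[Section 1] Introduction
\item[Section 2] Preliminaries
\item[Section 3] Basic equation
\item[Section 4] Estimates of the reduced action $w_n$
\item[Section 5] Estimates for $\gamma_n$
\item[Section 6] Main results for length gaps
\item[Section 7] Marked length spectrum and Dirichlet spectrum
\item[Section 8] Comments
\item[Section 9] Appendix: the non--coincidence condition
\item[References]
\end{enumerate}

\section{Introduction}

We study the billiard in a bounded convex domain $D\subset\mathbb{R}^2.$ Its boundary is a $C^2$ curve of length $\ell$ whose curvature, as a function of the arc length $s,$ satisfies
\begin{equation}\label{1.1}
\kappa>0,\qquad \kappa\in H^4(\mathbb{R}/\ell\mathbb{Z}).
\end{equation}
Such a domain will be called a {\em table}. Every $C^6$ boundary of positive curvature qualifies. Consider the periodic orbits that have $n$ reflections and go once around $\partial D,$ and let $\ell_n^-$ and $\ell_n^+$ be the infimum and the supremum of their lengths. We call
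\begin{equation}\label{1.2}
\gamma_n=\ell_n^+-\ell_n^-
\end{equation}
the $n$--th {\em length gap} of $D.$

Through the singularities of the wave trace \cite{AM}, lengths of periodic orbits are a principal source of information in M.~Kac's problem \cite{Kac} of recovering a domain from its Dirichlet spectrum. Many positive results concern {\em analytic} domains. Examples are the theorems of Y.~Colin de Verdi\`ere \cite{CdV} and S.~Zelditch \cite{Z09} on domains with symmetries; see the survey \cite{Z14}. They recover a Taylor series of the boundary, so both of the domains being compared have to be assumed analytic. This leads to the following problem.

\medskip
{\em Can one tell from the marked length spectrum, or from the Dirichlet spectrum, that a domain is analytic?}
\medskip

The heat invariants bound each Sobolev norm of $\kappa$ on an isospectral set (R.~Melrose \cite{Me}; B.~Osgood, R.~Phillips and P.~Sarnak \cite{OPS}), but these results stop at $C^\infty.$ For the gaps (\ref{1.2}) two direct theorems are known. S.~Marvizi and R.~Melrose \cite{MM} proved that
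$$
\partial D\in C^\infty\quad\Rightarrow\quad \gamma_n=O(n^{-k})\ \text{ for every } k,
$$
and P.~Mart\'in, R.~Ram\'irez-Ros and A.~Tamarit-Sariol \cite{MRT} proved that
$$
\partial D\ \text{is analytic}\quad\Rightarrow\quad \gamma_n=O(e^{-cn})\ \text{ for some } c>0.
$$
We know of no converse to either statement. Tables with {\em vanishing} gaps have been studied in connection with Birkhoff's conjecture. The theorems of A.~Avila, J.~De Simoi and V.~Kaloshin \cite{ADK}, V.~Kaloshin and A.~Sorrentino \cite{KS} and I.~Koval \cite{Ko} treat tables close to an ellipse. H.~Hezari and S.~Zelditch \cite{HZ} used the first of them to show that ellipses of small eccentricity are determined by their spectra.

For the Hill operator $-d^2/dx^2+v$ the corresponding converses are classical. H.~Hochstadt \cite{Ho} showed that a real potential with finitely many open gaps is smooth, and E.~Trubowitz \cite{Tr} that it is analytic exactly when the gaps decay exponentially. Building on \cite{KM}, P.~Djakov and B.~Mityagin \cite{DM06,DM09} obtained such equivalences for general weights and for singular potentials. Their idea is to eliminate the non--resonant frequencies and to read what is left as a nonlinear perturbation of the $n$--th Fourier coefficient of $v.$ On high frequencies this perturbation is small in all weighted norms at once, so decay can be carried from the gaps back to $v.$

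We transfer this idea to billiards. After a dilation we may assume that $\int_0^\ell\kappa^{2/3}ds=2\pi.$ The part of the potential is played by the logarithm of the curvature, written in V.~Lazutkin's parameter \cite{La}:
\begin{equation}\label{1.3}
x=\int_0^s\kappa^{2/3}ds,\qquad v(x)=\frac13\log\kappa=\sum_{k\in\mathbb{Z}}v_ke^{ikx}.
\end{equation}
Given a weight $\omega,$ one may ask whether the conditions
$$
(A)\ \ \sum_{n}\big(n^4\omega(n)|v_n|\big)^2<\infty,\qquad
(B)\ \ \sum_{n}\big(n^6\omega(n)\gamma_n\big)^2<\infty
$$
are equivalent. We prove that they are, for every table and every subexponential weight, and that exponential decay of $\gamma_n$ forces analyticity (Theorem~\ref{thm11}). No symmetry and no closeness to an ellipse is assumed.

For the marked length spectrum this solves the above problem for all tables (Theorem~\ref{thm15}). For the Dirichlet spectrum it solves the problem within the Marvizi--Melrose class of smooth tables. If the analytic domain is nearly circular, the competitor may be any smooth plane domain (Theorem~\ref{thm18}).

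Sections 3--5 lead to the central estimate, Theorem~\ref{thm9}. Sections 6 and 7 draw the conclusions. Section 8 discusses the origin of the arguments and the limits of the results. A geometric lemma needed only for the Dirichlet spectrum is placed in the Appendix.

\section{Preliminaries}

By (\ref{1.3}), the arc length and the tangent angle $\psi$ satisfy $ds/dx=e^{-2v}$ and $d\psi/dx=e^{v}.$ So, up to a rigid motion, $\partial D\subset\mathbb{C}$ is the curve
\begin{equation}\label{2.1}
Z(x)=\int_0^xe^{-2v+i\psi},\qquad \psi(x)=\int_0^xe^{v}.
\end{equation}
It follows from (\ref{1.3}) and (\ref{2.1}) that, for an integer $m\ge4,$ we have $\kappa\in H^m$ if and only if $v\in H^m.$ Also, $\partial D$ is $C^\infty,$ Gevrey of order $\nu>1,$ or analytic if and only if $v$ is, because these classes are stable under integration, composition and inversion of diffeomorphisms.

A {\em weight} is an even sequence $\omega=(\omega(k))_{k\in\mathbb{Z}}$ with $\omega(0)=1,$ such that $\omega(k)$ is nondecreasing for $k\geq0$ and $k^{-1}\log\omega(k)$ is nonincreasing for $k\ge1.$ Then $\omega(j+k)\le\omega(j)\omega(k).$ Products and minima of weights are weights, and so is $\min(\omega,\tau)$ for a number $\tau\ge1.$ Examples are $(1+|k|)^r$ with $r\ge0,$ and $\exp(c|k|^{1/\nu})$ with $c>0,$ $\nu\ge1.$ A weight is {\em subexponential} if $k^{-1}\log\omega(k)\to0.$

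Let $H^r(\omega)$ be the space of $2\pi$--periodic functions $f=\sum f_ke^{ikx}$ with
$$
\|f\|_{r,\omega}^2=\sum_k(1+|k|)^{2r}\omega(k)^2|f_k|^2<\infty .
$$
We omit $\omega$ if $\omega\equiv1.$ The inequalities of Young and Cauchy give
\begin{equation}\label{2.2}
\|fg\|_{r,\omega}\le2^{r+1}\|f\|_{r,\omega}\|g\|_{r,\omega},\qquad r\ge1 .
\end{equation}

{\em Convention.} In Sections 2--5, $v$ is a real $2\pi$--periodic function with $\|v\|_4\le M;$ in particular, $v$ is bounded in $C^3.$ The positive constants $C$ and $c,$ the symbols $O(\cdot),$ and the meaning of ``small'' and ``large'' depend on $M$ only. They never depend on a weight. Unless a table is mentioned, the curve (\ref{2.1}) need not be closed.

\medskip
We use the generating function
\begin{equation}\label{2.3}
F(x,y)=24\Big(\int_x^{x+y}e^{-2v}-|Z(x+y)-Z(x)|\Big),\qquad y\ge0,
\end{equation}
which compares an arc with its chord. It is $2\pi$--periodic in $x.$ Put
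\begin{equation}\label{2.4}
g(t)=v(x+ty)-v(x),\quad 0\le t\le1,\qquad \rho=ye^{v(x)},
\end{equation}
let $E$ be the entire function $E(\zeta)=(1-\cos\sqrt\zeta)/\zeta,$ and define
\begin{equation}\label{2.5}
\begin{gathered}
a=\int_0^1e^{-2g},\qquad q(t,t')=\int_{t'}^te^{g},\\
b=\int_0^1\!\!\int_0^1e^{-2g(t)-2g(t')}q^2E(\rho^2q^2)\,dt\,dt',\qquad
G=\frac{24\,b}{a+\sqrt{a^2-\rho^2b}} .
\end{gathered}
\end{equation}
The arc in (\ref{2.3}) has length $ye^{-2v(x)}a.$ Since $\psi(x+ty)-\psi(x+t'y)=\rho q(t,t'),$ the squared chord equals $y^2e^{-4v(x)}(a^2-\rho^2b).$ Therefore
\begin{equation}\label{2.6}
F(x,y)=y^3G(x,y).
\end{equation}

\begin{Lemma}\label{lem1}
Let $\mathcal X$ be a commutative algebra with unit, complete in a norm such that $\|1\|=1$ and $\|f_1f_2\|\le16\|f_1\|\|f_2\|.$ There are absolute constants $\eta_0,C_0>0$ with the following property. If $g:[0,1]\to\mathcal X$ is continuous, $\rho\in\mathcal X,$ and $\|g(t)\|,\|\rho\|\le\eta\le\eta_0$ for all $t,$ then (\ref{2.5}) defines an element $G\in\mathcal X,$ and
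$$
\Big\|G-1-\int_0^1\mu(t)g(t)\,dt\Big\|\le C_0\eta^2,\qquad \mu(t)=36\,t(1-t)-6 .
$$
\end{Lemma}

\begin{proof}
For small $\eta$ the exponentials, the function $E,$ the root and the reciprocal in (\ref{2.5}) are given by convergent power series. Up to terms of norm $O(\eta^2),$
$$
a=1-2\int_0^1g,\qquad q=t-t'+\int_{t'}^tg,\qquad E(\rho^2q^2)=\frac12,\qquad G=\frac{12b}{a}.
$$
We have $\int_0^1(t-t')^2dt'=\frac13-t(1-t),$ and
$$
\int_0^1\!\!\int_0^1(t-t')\Big(\int_{t'}^tg\Big)dt\,dt'=\int_0^1t(1-t)g(t)\,dt .
$$
Hence $b=\frac1{12}+\int_0^1\big(3t(1-t)-\frac23\big)g(t)\,dt+O(\eta^2),$ and the claim follows.
\end{proof}

Observe that $\mu=-3\,(t^2(1-t)^2)''.$ So, for $g$ from (\ref{2.4}), the linear term is
\begin{equation}\label{2.7}
Q(x,y):=\int_0^1\mu(t)v(x+ty)\,dt=-3y^2\int_0^1t^2(1-t)^2v''(x+ty)\,dt .
\end{equation}

\begin{Lemma}\label{lem2}
For small $y>0$ we have
\begin{equation}\label{2.8}
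\begin{gathered}
F=y^3+O(y^5),\qquad F_y=3y^2+O(y^4),\qquad F_x=O(y^4),\\
F_{yy}=6y+O(y^3),\qquad F_{xy}=O(y^3),\qquad F_{xx}=O(y^4).
\end{gathered}
\end{equation}
If $\tilde F$ corresponds to another real function $\tilde v$ with $\|\tilde v\|_4\le M,$ then
\begin{equation}\label{2.9}
|F-\tilde F|\le Cy^3\sup|v-\tilde v| .
\end{equation}
\end{Lemma}

\begin{proof}
If $y_0$ is small and $0\le y\le y_0,$ then $a$ and $a^2-\rho^2b$ are close to $1.$ So (\ref{2.4}) and (\ref{2.5}) show that $G$ is bounded in $C^3(\mathbb{R}\times[0,y_0]).$ They also show that $G(x,y)$ is a Lipschitz function of $v$ in the uniform norm, which is (\ref{2.9}). Lemma~\ref{lem1} with $\mathcal X=\mathbb{C}$ and (\ref{2.7}) give $G=1+O(y^2).$ Thus $G_y,$ $G_x$ and $G_{xx}$ vanish at $y=0,$ so they are $O(y).$ Now (\ref{2.8}) follows from (\ref{2.6}).
\end{proof}

Let $D$ be a table. We describe a billiard orbit by its points of reflection $Z(x_j),$ where the steps $y_j=x_{j+1}-x_j$ lie in $(0,2\pi).$ The law of reflection says that the total length of two consecutive chords is stationary with respect to their common vertex, that is,
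\begin{equation}\label{2.10}
F_x(x_j,y_j)-F_y(x_j,y_j)+F_y(x_{j-1},y_{j-1})=0 .
\end{equation}
An orbit, or any inscribed polygon, has {\em type} $(p,n)$ if $x_{j+n}=x_j+2\pi p.$ Its length is then
\begin{equation}\label{2.11}
p\ell-\frac1{24}\sum_{j=0}^{n-1}F(x_j,y_j).
\end{equation}
Reversal of direction changes the type to $(n-p,n).$ The numbers $\ell_n^\pm$ refer to type $(1,n).$

Let $\varphi_j\in(0,\pi)$ be the angle from the tangent at $Z(x_j)$ to the outgoing chord. Along the $j$--th arc, the angle $\alpha$ from the chord to the tangent runs from $-\varphi_j$ to $\varphi_{j+1}.$ Both ends of the arc lie on the chord, so $\int\kappa^{-1}\sin\alpha\,d\alpha=0.$ With $\Theta=\max\kappa/\min\kappa$ we obtain
\begin{equation}\label{2.12}
\psi(x_{j+1})-\psi(x_j)=\varphi_j+\varphi_{j+1},\qquad
\frac1\Theta\le\frac{1-\cos\varphi_{j+1}}{1-\cos\varphi_j}\le\Theta .
\end{equation}

\begin{Lemma}\label{lem3}
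If a step $y_i$ of an orbit (or of a segment of an orbit) in a table is small, then $y_j=y_i(1+O(y_i))$ for all steps with $|x_j-x_i|\le4\pi.$
\end{Lemma}

\begin{proof}
By (\ref{2.12}), consecutive steps are comparable. Suppose that one of $y_{j-1},y_j$ is below a small constant $y_*.$ Then (\ref{2.10}) and (\ref{2.8}) give $y_j^2-y_{j-1}^2=O(y_j^4),$ whence
$$
|1/y_j-1/y_{j-1}|\le C\min(y_{j-1},y_j).
$$
If $1/y_i>1/y_*+4\pi C,$ induction on $|j-i|$ yields $|1/y_j-1/y_i|\le C|x_j-x_i|$ and $y_j<y_*$ as long as $|x_j-x_i|\le4\pi.$
\end{proof}

The {\em marked length spectrum} of a table is the function $\mathcal M(p,n),$ $0<p<n,$ equal to the greatest length of an orbit of type $(p,n).$ The {\em non--coincidence condition} of Marvizi and Melrose is the following.

\medskip
(NC) {\em There is $\eta>0$ such that no orbit of type $(p,n)$ with $2\le p\le n-2$ has its length in $(\ell-\eta,\ell).$}
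\medskip

It holds for generic smooth tables \cite{MM}. It also holds for all analytic tables and all nearly circular ones (Lemma~\ref{lem19}). We can now collect our results; they are proved as Theorems \ref{thm11}, \ref{thm15} and \ref{thm18}.

\medskip
{\bf Main Theorem.} {\em Let $D$ be a table.

(a) For every subexponential weight, (A) and (B) are equivalent. The boundary $\partial D$ is analytic if and only if $\gamma_n=O(e^{-cn})$ for some $c>0.$

(b) If $\partial D$ is $C^\infty,$ Gevrey of order $\nu,$ or analytic, then so is the boundary of every table with the same marked length spectrum.

(c) Let $\partial D$ be analytic, and let $D'$ be a bounded plane domain with $C^\infty$ boundary and the same Dirichlet spectrum. Then $\partial D'$ is analytic, provided that either $D'$ is a table satisfying (NC), or $D$ has perimeter $2\pi$ and $\|\kappa-1\|_{H^1}$ is less than an absolute constant.}

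\section{Basic equation}

From now on $n$ is large and $h=2\pi/n.$ Let $\mathcal P$ be the set of chains $X=(x_0,\dots,x_n)$ whose steps satisfy $h/2\le y_j\le2h,$ and let
$$
W(X)=\sum_{j=0}^{n-1}F(x_j,y_j).
$$
A chain is {\em interior} if all these inequalities are strict, and {\em closed} if $x_n=x_0+2\pi.$ We use two families of compact convex slices of $\mathcal P$:
$$
\mathcal P_\theta=\Big\{X\ \text{closed}:\ \frac1n\sum_{j=0}^{n-1}(x_j-jh)=\theta\Big\},\qquad
\mathcal P_{x,x'}=\{x_0=x,\ x_n=x'+2\pi\},
$$
where $|x'-x|\le1.$ Put
\begin{equation}\label{3.1}
w_n(\theta)=\min_{\mathcal P_\theta}W,\qquad U_n(x,x')=\min_{\mathcal P_{x,x'}}W .
\end{equation}
We call $w_n$ the {\em reduced action}.

\begin{Lemma}\label{lem4}
(a) On each slice the minimum of $W$ is attained at an interior chain, and the restriction of $W$ to the slice has no other interior critical point. The functions $w_n$ and $U_n$ are $C^2,$ and
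\begin{equation}\label{3.2}
w_n=nh^3+O(h^4),\qquad \|U_n''\|\le Cn^{-2},\qquad -\partial_x\partial_{x'}U_n\ge cn^{-2}.
\end{equation}

(b) For a table, each of the periodic functions
\begin{equation}\label{3.3}
L_n(\theta)=\ell-\frac{w_n(\theta)}{24},\qquad \Lambda_n(x)=\ell-\frac{U_n(x,x)}{24}
\end{equation}
has maximum $\ell_n^+$ and minimum $\ell_n^-.$ In particular,
\begin{equation}\label{3.4}
\ell_n^\pm=\ell-\frac{\pi^3}{3n^2}+O(n^{-4}).
\end{equation}
\end{Lemma}

\begin{proof}
(a) For $\xi\in\mathbb{R}^{n+1}$ put $\eta_j=\xi_{j+1}-\xi_j.$ By (\ref{2.8}),
\begin{equation}\label{3.5}
W''(X)[\xi,\xi]=6\sum y_j\eta_j^2+O\Big(h^2\sum\eta_j^2+h^4\sum\xi_j^2\Big),
\end{equation}
where all sums are over $0\le j<n.$ If $\xi$ is tangent to a slice, then $\xi_0=0$ or $\sum\xi_j=0,$ so $\sum\xi_j^2\le n^2\sum\eta_j^2.$ Hence the Hessian of $W$ is positive definite on every slice.

Each slice contains a chain with equal steps $\bar y,$ where $|\bar y-h|\le h/(2\pi).$ Comparing the minimizer with this chain, we obtain
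$$
\sum(y_j-\bar y)^2(y_j+2\bar y)=\sum y_j^3-n\bar y^3\le Cnh^5 .
$$
So the minimizer has $y_j=\bar y+O(h^{3/2}),$ it is interior, and the first relation in (\ref{3.2}) holds. By strict convexity there is no other critical point. By the implicit function theorem, $w_n$ and $U_n$ are $C^2.$

The Hessian of $U_n,$ evaluated on a vector $(\alpha,\alpha'),$ is the minimum of (\ref{3.5}) over all $\xi$ with $\xi_0=\alpha,$ $\xi_n=\alpha',$ where $X$ is the minimizer. For such $\xi$ we have $\sum\xi_j^2\le2n\alpha^2+2n^2\sum\eta_j^2,$ and the least value of $\sum\eta_j^2$ is $(\alpha'-\alpha)^2/n.$ Therefore this Hessian equals
$$
\frac{6\bar y}{n}\Big((\alpha'-\alpha)^2+O(h^{1/2})(\alpha^2+\alpha'^2)\Big),
$$
which gives the rest of (\ref{3.2}).

(b) An orbit of type $(1,n)$ has a step $y_i\le h.$ By Lemma~\ref{lem3}, all its steps equal $h(1+O(h)).$ In view of (\ref{2.10}), the orbits of type $(1,n)$ are exactly the critical points of $W$ on the set of closed interior chains. This set is foliated by the slices $\mathcal P_\theta,$ and also by the slices $\mathcal P_{x,x}.$ By (a), these critical points are the minimizers on those slices for which $w_n'(\theta)=0,$ respectively $\frac{d}{dx}U_n(x,x)=0.$ So, by (\ref{2.11}), the lengths of the orbits of type $(1,n)$ are the critical values of $L_n,$ and also those of $\Lambda_n.$
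\end{proof}

The same argument shows that $\Lambda_n(x)$ is the length of the only billiard path with $n$ chords that starts at $Z(x)$ and returns there after one turn. This is the {\em loop function} of \cite{MM,HZ}, and it will be used in Section 7. For Fourier analysis $w_n$ is better suited, because its definition treats all vertices alike.

The resonant frequencies are the multiples of $n.$ The projection on them is
$$
\Pi f(\theta)=\frac1n\sum_{j=0}^{n-1}f(\theta+jh)=\sum_{m\in\mathbb{Z}}f_{mn}e^{imn\theta}.
$$
Let $J$ and $J^*$ be the Fourier multipliers with symbols $h/(e^{ikh}-1)$ and $h/(e^{-ikh}-1)$ for $n\nmid k,$ and $0$ for $n\mid k.$ They are real linear combinations of shifts by multiples of $h.$ Their symbols are bounded by $h/(2\sin(h/2))\le2.$ For a function $f(x,y)$ and a periodic function $z$ we write
\begin{equation}\label{3.6}
f[z](\theta)=f\big(\theta+Jz(\theta),\,h+hz(\theta)\big).
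\end{equation}
Finally, put $P(x,y)=F(x,y)-y^3.$

\begin{Lemma}\label{lem5}
Let $z$ be a real continuous $2\pi$--periodic function with $|z|<1/2$ that satisfies
\begin{equation}\label{3.7}
z=-\frac12(1-\Pi)z^2-\frac1{6h^3}\Big(J^*P_x[z]+h(1-\Pi)P_y[z]\Big).
\end{equation}
Then $\Pi z=0$ and $w_n=n\,\Pi F[z].$
\end{Lemma}

\begin{proof}
Clearly $\Pi z=0,$ so $Jz(\theta+h)-Jz(\theta)=hz(\theta).$ Also $\Pi Jz=0.$ Hence
$$
x_j=\theta+jh+Jz(\theta+jh)
$$
is an interior chain in $\mathcal P_\theta,$ with steps $h+hz(\theta+jh).$ On this chain the left side of (\ref{2.10}) equals $\mathcal E(\theta+jh),$ where
$$
\mathcal E=F_x[z]+F_y[z](\cdot-h)-F_y[z].
$$
Since $F_x=P_x$ and $F_y[z]=3h^2(1+z)^2+P_y[z],$ we have
$$
J^*\mathcal E=J^*P_x[z]+6h^3z+3h^3(1-\Pi)z^2+h(1-\Pi)P_y[z].
$$
This vanishes by (\ref{3.7}), so $\mathcal E=\Pi\mathcal E.$ Thus $\mathcal E(\theta+jh)$ does not depend on $j,$ which is the Lagrange condition on $\mathcal P_\theta.$ By Lemma~\ref{lem4}(a) our chain is the minimizer, and the value of $W$ on it is $n\,\Pi F[z](\theta).$
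\end{proof}

We call (\ref{3.7}) the {\em basic equation}.

\section{Estimates of the reduced action $w_n$}

The substitution (\ref{3.6}) need not preserve a weighted space. For this reason we first solve the basic equation for a trigonometric polynomial. Throughout this section $\omega$ is any weight, and
\begin{equation}\label{4.1}
K=n^{3/2},\qquad v_k=0\ \text{ for }|k|>K,\qquad \|v\|_{4,\omega}\le M .
\end{equation}
Put $\tilde\omega(k)=\omega(k)e^{|k|/K}$ and $\Delta=\{y\in\mathbb{C}:|y-h|<1/K\}.$ Then $|y|\le2h$ on $\Delta,$ and
\begin{equation}\label{4.2}
\|v(\cdot+ty)\|_{4,\tilde\omega}\le e^2M,\qquad y\in\Delta,\quad 0\le t\le1 .
\end{equation}
If $y\mapsto f(\cdot,y)$ is a holomorphic map from $\Delta$ to $H^1(\tilde\omega),$ we write
$$
|f|_\Delta=\sup_{y\in\Delta}\|f(\cdot,y)\|_{1,\tilde\omega}.
$$
For functions of one variable we use the norm $\|f\|=4\|f\|_{1,\omega}.$ It dominates the uniform norm, and $\|fg\|\le\|f\|\|g\|$ by (\ref{2.2}).

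\begin{Lemma}\label{lem6}
For large $n$ the function $G$ extends holomorphically to $y\in\Delta.$ We have $G=1+Q+R,$ where $Q$ is given by (\ref{2.7}), and
\begin{equation}\label{4.3}
\|R(\cdot,h)\|_{3,\omega}\le Ch^2,\qquad |P|_\Delta+|P_x|_\Delta+h|P_y|_\Delta\le Ch^5 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal X$ be the algebra of holomorphic maps from $\Delta$ to $H^3(\tilde\omega)$ with finite norm
$$
\|f\|_{\mathcal X}=\sup_{y\in\Delta}\big(\|f(\cdot,y)\|_{3,\tilde\omega}+h\|f_y(\cdot,y)\|_{3,\tilde\omega}\big).
$$
By (\ref{2.2}) it satisfies the hypotheses of Lemma~\ref{lem1}. We have
$$
g(t)=y\int_0^tv'(x+t'y)\,dt',\qquad \partial_yg(t)=tv'(x+ty),\qquad \rho=ye^{v(x)} .
$$
So (\ref{4.2}) gives $\|g(t)\|_{\mathcal X},\|\rho\|_{\mathcal X}\le Ch,$ and Lemma~\ref{lem1} yields $\|R\|_{\mathcal X}\le Ch^2.$ Evaluation at a real point $(x,y)$ is a continuous homomorphism of $\mathcal X,$ so the element $G\in\mathcal X$ does extend the function $G$ of (\ref{2.6}).

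By the second expression in (\ref{2.7}) and by (\ref{4.2}),
$$
|Q|_\Delta+|Q_x|_\Delta+h|Q_y|_\Delta\le Ch^2,
$$
since at most three derivatives of $v$ occur. The same bound holds for $R.$ As $P=y^3(Q+R),$ this proves (\ref{4.3}).
\end{proof}

\begin{Lemma}\label{lem7}
If $|f|_\Delta<\infty$ and $\|z\|,\|z'\|\le1/(4K),$ then
$$
\|f[z]\|\le C|f|_\Delta,\qquad \|f[z]-f[z']\|\le CK|f|_\Delta\|z-z'\| .
$$
\end{Lemma}

\begin{proof}
The function $f$ is holomorphic for $|\mathrm{Im}\,x|<1/K,$ $y\in\Delta.$ Put $f_{jl}=\partial_x^j\partial_y^lf(\cdot,h)/(j!\,l!).$ The inequality $|k|^j/j!\le K^je^{|k|/K}$ and Cauchy's estimate in $y$ give $\|f_{jl}\|\le4K^{j+l}|f|_\Delta.$ Since $\|Jz\|,\|hz\|\le2\|z\|\le1/(2K),$ the Taylor series
$$
f[z]=\sum_{j,l\ge0}f_{jl}\,(Jz)^j(hz)^l
$$
converges in norm, and its terms are bounded by $4\cdot2^{-j-l}|f|_\Delta.$ Replacing $z$ by $z'$ changes a term by at most $8K(j+l)2^{1-j-l}|f|_\Delta\|z-z'\|.$ Summation gives both estimates.
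\end{proof}

\begin{Proposition}\label{prop8}
Assume (\ref{4.1}). For large $n$ there is a real number $c_n$ such that
\begin{equation}\label{4.4}
\sup_\theta\Big|\frac{w_n(\theta)}{nh^3}-c_n+\frac{18}{\pi^2}\sum_{m\ne0}\frac{v_{mn}}{m^2}e^{imn\theta}\Big|\le\frac{C}{n^5\omega(n)} .
\end{equation}
\end{Proposition}

\begin{proof}
Let $\Phi(z)$ denote the right side of (\ref{3.7}). We consider it on the ball $\|z\|\le1/(4K)$ of real functions in $H^1(\omega).$ By Lemmas \ref{lem6} and \ref{lem7},
$$
\|\Phi(0)\|\le Ch^2,\qquad \|\Phi(z)-\Phi(z')\|\le\Big(\frac1{4K}+CKh^2\Big)\|z-z'\| .
$$
Now $Kh^2=4\pi^2n^{-1/2}\to0.$ So for large $n$ the map $\Phi$ has Lipschitz constant at most $1/2$ and takes the ball into itself. Its fixed point $z$ solves the basic equation, and $\|z\|\le Ch^2.$ From
$$
P[z]-P[0]=\int_0^1\big(P_x[tz]\,Jz+hP_y[tz]\,z\big)\,dt
$$
and the same two lemmas we get $\|P[z]-P[0]\|\le Ch^7.$ Since $F[z]=h^3(1+z)^3+P[z]$ and $\Pi z=0,$ Lemma~\ref{lem5} gives
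\begin{equation}\label{4.5}
\frac{w_n}{nh^3}=1+\Pi Q(\cdot,h)+\Pi R(\cdot,h)+\Pi S,
\end{equation}
where $S=3z^2+z^3+h^{-3}(P[z]-P[0])$ satisfies $\|S\|\le Ch^4.$

We have $\int_0^1\mu=0,$ and $\int_0^1\mu(t)e^{2\pi imt}dt=-18/(\pi^2m^2)$ for $m\neq0.$ So the first expression in (\ref{2.7}) shows that
$$
\Pi Q(\cdot,h)=-\frac{18}{\pi^2}\sum_{m\ne0}\frac{v_{mn}}{m^2}e^{imn\theta}.
$$
For $r\ge1$ the Cauchy inequality gives
$$
\sup|\Pi f-f_0|\le\sum_{m\ne0}|f_{mn}|\le\frac{2\|f\|_{r,\omega}}{n^r\omega(n)} .
$$
We apply this to $R(\cdot,h)$ with $r=3$ and to $S$ with $r=1.$ Each of the last two terms in (\ref{4.5}) is then a constant plus $O(n^{-5}\omega(n)^{-1}).$ This proves (\ref{4.4}).
\end{proof}

\section{Estimates for $\gamma_n$}

The restriction on the degree of $v$ can be removed because $w_n$ is a minimum, and a minimum is stable under uniformly small perturbations.

\begin{Theorem}\label{thm9}
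For every $M$ there are $N(M)$ and $C=C(M)$ with the following property. Let $D$ be a table and let $\omega$ be any weight such that $\|v\|_{4,\omega}\le M.$ Then, for $n\ge N(M)$ and a suitable real number $c_n',$
\begin{equation}\label{5.1}
\sup_\theta\Big|L_n(\theta)-c_n'-\frac{6\pi}{n^2}\sum_{m\ne0}\frac{v_{mn}}{m^2}e^{imn\theta}\Big|\le\frac{C}{n^7\omega(n)},
\end{equation}
and
\begin{equation}\label{5.2}
12\pi|v_n|-\frac{C}{n^5\omega(n)}\le n^2\gamma_n\le24\pi\sum_{m\ge1}\frac{|v_{mn}|}{m^2}+\frac{C}{n^5\omega(n)} .
\end{equation}
\end{Theorem}

\begin{proof}
Let $\tilde v=\sum_{|k|\le K}v_ke^{ikx}$ with $K=n^{3/2},$ and let $\tilde w_n$ be its reduced action. Proposition~\ref{prop8} applies to $\tilde v.$ By the Cauchy inequality,
\begin{equation}\label{5.3}
\sup|v-\tilde v|\le\sum_{|k|>K}|v_k|\le\frac{CK^{-7/2}}{\omega(n)}\le\frac{C}{n^5\omega(n)} .
\end{equation}
The numbers $w_n(\theta)$ and $\tilde w_n(\theta)$ are minima over the same set $\mathcal P_\theta.$ So (\ref{2.9}) gives $|w_n-\tilde w_n|\le Cnh^3\sup|v-\tilde v|.$ By (\ref{5.3}), passing from $\tilde v$ to $v$ changes both $w_n/(nh^3)$ and the series in (\ref{4.4}) by $O(n^{-5}\omega(n)^{-1}).$ Thus (\ref{4.4}) holds for $v.$ Since $nh^3/24=\pi^3/(3n^2),$ we obtain (\ref{5.1}).

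By Lemma~\ref{lem4}(b), $\gamma_n=\max L_n-\min L_n.$ This gives the upper bound in (\ref{5.2}). It also shows that the $n$--th Fourier coefficient of $L_n$ has modulus at most $\gamma_n/2,$ which gives the lower bound.
\end{proof}

\section{Main results for length gaps}

The error term in (\ref{5.2}) is smaller, by a factor $1/n,$ than the bound $|v_n|\le Mn^{-4}\omega(n)^{-1}$ contained in the hypothesis. Moreover, the constants are the same for all weights. We use these two facts to raise the weight gradually.

\begin{Proposition}\label{prop10}
Let $D$ be a table, and let $\omega_0,\omega$ be weights such that
$$
v\in H^4(\omega_0),\qquad \sum_n\big(n^6\omega_0(n)\omega(n)\gamma_n\big)^2<\infty .
$$
Then $v\in H^4\big(\omega_0\min(\omega,e^{\varepsilon|k|})\big)$ for some $\varepsilon>0.$
\end{Proposition}

\begin{proof}
Put $A=\|v\|_{4,\omega_0}$ and $M=2A+2.$ Let $\omega'$ be any weight with $\omega'\le\omega_0\omega$ and $\|v\|_{4,\omega'}\le M.$ By (\ref{5.2}),
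$$
(1+n)^4\omega'(n)|v_{\pm n}|\le C\big(n^6\omega_0(n)\omega(n)\gamma_n+1/n\big),\qquad n\ge N(M),
$$
with $C=C(M).$ The right side is square summable and does not depend on $\omega'.$ So we can fix $N\ge N(M)$ such that, for all these weights $\omega',$ the tail of $v$ satisfies
\begin{equation}\label{6.1}
\Big\|\sum_{|k|>N}v_ke^{ikx}\Big\|_{4,\omega'}\le1 .
\end{equation}

Next define $\varepsilon$ by $e^{\varepsilon N}=2,$ and consider the weights
\begin{equation}\label{6.2}
\omega^\tau(k)=\omega_0(k)\min\big(\omega(k),e^{\varepsilon|k|},\tau\big),\qquad \tau\ge1 .
\end{equation}
Put $f(\tau)=\|v\|_{4,\omega^\tau}.$ Then $f(1)=A,$ and $f(\tau)\le f(\tau')\le(\tau'/\tau)f(\tau)$ for $\tau\le\tau'.$ Hence $f$ is finite and continuous.

For $|k|\le N$ we have $\omega^\tau(k)\le2\omega_0(k),$ so the head $\sum_{|k|\le N}v_ke^{ikx}$ has norm at most $2A$ in $H^4(\omega^\tau).$ Together with (\ref{6.1}) this shows that
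$$
f(\tau)\le2A+2\quad\Rightarrow\quad f(\tau)\le2A+1 .
$$
By continuity, $f(\tau)\le2A+1$ for all $\tau\ge1.$ It remains to let $\tau\to\infty$ and use monotone convergence.
\end{proof}

\begin{Theorem}\label{thm11}
Let $D$ be a table. Then $(A)\Rightarrow(B)$ for every weight, and $(B)\Rightarrow(A)$ for every subexponential weight. Moreover, $\partial D$ is analytic if and only if $\gamma_n=O(e^{-cn})$ for some $c>0.$
\end{Theorem}

\begin{proof}
Condition (A) means that $v\in H^4(\omega).$ In that case, for each $m\ge1,$ the sequence $(n^4\omega(n)v_{mn})_{n\ge1}$ has $\ell^2$--norm at most $m^{-4}\|v\|_{4,\omega}.$ So the upper bound in (\ref{5.2}) and the triangle inequality give (B).

If (B) holds, then Proposition~\ref{prop10} with $\omega_0\equiv1$ gives $v\in H^4(\min(\omega,e^{\varepsilon|k|})).$ For a subexponential weight this minimum equals $\omega(k)$ when $|k|$ is large, so (A) holds.

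Finally, $v$ is analytic if and only if $v\in H^4(e^{\varepsilon|k|})$ for some $\varepsilon>0.$ If this is so, the gaps decay exponentially by the first part. If $\gamma_n=O(e^{-cn}),$ then Proposition~\ref{prop10} with $\omega_0\equiv1$ and $\omega(k)=e^{c|k|/2}$ shows that $v$ is analytic.
\end{proof}

The weights $(1+|k|)^{m-4}$ and $\exp(c|k|^{1/\nu})$ give the following.

\begin{Corollary}\label{cor12}
For every table:

(a) $\kappa\in H^m,$ where $m\ge4$ is an integer, if and only if $\sum n^{2m+4}\gamma_n^2<\infty;$

(b) $\partial D\in C^\infty$ if and only if $\gamma_n=O(n^{-k})$ for every $k;$

(c) $\partial D$ is Gevrey of order $\nu>1$ if and only if $\gamma_n=O(\exp(-cn^{1/\nu}))$ for some $c>0.$
\end{Corollary}

The next statement is the counterpart of Hochstadt's theorem on finite--gap potentials.

\begin{Corollary}\label{cor13}
Suppose that, for all large $n,$ every boundary point of a table is a vertex of an orbit of type $(1,n).$ Then the boundary is analytic.
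\end{Corollary}

\begin{proof}
By the proof of Lemma~\ref{lem4}(b), every $x$ is a critical point of $\Lambda_n.$ So $\gamma_n=0$ for large $n,$ and Theorem~\ref{thm11} applies.
\end{proof}

\section{Marked length spectrum and Dirichlet spectrum}

In this section constants may depend on the tables under consideration.

\subsection{The marked length spectrum}

The function $\mathcal M$ records $\ell_n^+=\mathcal M(1,n)$ but not $\ell_n^-.$ We recover the size of $\gamma_n$ from the values of $\mathcal M$ at rotation numbers close to $1/n.$

We use the following standard facts of Aubry--Mather theory \cite{Ba,Si}. The number $\mathcal M(p,n)$ is the greatest length of all inscribed polygons of type $(p,n),$ and $\mathcal M(kp,kn)=k\mathcal M(p,n).$ A longest orbit of type $(p,n)$ is ordered like a rotation: for all integers $j,n',p',$ the number $x_{j+n'}-x_j-2\pi p'$ has the same sign as $n'p/n-p'.$ Put
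\begin{equation}\label{7.1}
d_n=\inf_{m>n+1}\big\{2m\mathcal M(1,n)-\mathcal M(m+1,mn)-\mathcal M(m-1,mn)\big\}.
\end{equation}

\begin{Lemma}\label{lem14}
For every table and all large $n$ we have $c\gamma_n\le d_n\le C\sqrt{\gamma_n}.$
\end{Lemma}

\begin{proof}
Step 1. Let $m>n+1,$ and take a longest orbit of type $(m\pm1,mn).$ The number $(m\pm1)/(mn)$ lies strictly between $1/(n+1)$ and $1/(n-1).$ So for all $j$
$$
x_{j+n-1}<x_j+2\pi<x_{j+n+1}.
$$
Hence one of any $n-1$ consecutive steps is less than $2\pi/(n-1).$ By Lemma~\ref{lem3} and the same two inequalities, all steps equal $h(1+O(h)).$ Put $a_i=x_{in}-2\pi i.$ Then
\begin{equation}\label{7.2}
a_m=a_0\pm2\pi,\qquad |a_{i+1}-a_i|\le1 .
\end{equation}
By Lemma~\ref{lem4}(a), the $i$--th block of $n$ steps, shifted by $-2\pi i,$ is the minimizer in $\mathcal P_{a_i,a_{i+1}}.$ Conversely, for any sequence satisfying (\ref{7.2}) these minimizers join into a polygon of type $(m\pm1,mn).$ Thus, by (\ref{2.11}),
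\begin{equation}\label{7.3}
24\big((m\pm1)\ell-\mathcal M(m\pm1,mn)\big)=\min\sum_{i=0}^{m-1}U_n(a_i,a_{i+1}),
\end{equation}
where the minimum is over the sequences (\ref{7.2}).

Step 2. Put $B(x)=U_n(x,x)-24(\ell-\ell_n^+).$ By Lemma~\ref{lem4}, $\min B=0,$ $\max B=24\gamma_n$ and $|B''|\le Cn^{-2}.$ Write
$$
U_n(x,x')=U_n(x,x)+\int_x^{x'}\partial_2U_n(t,t)\,dt+V(x,x'),
$$
where $V(x,x')=-\int_x^{x'}\!\int_x^t\partial_1\partial_2U_n(t',t)\,dt'\,dt.$ By (\ref{3.2}),
\begin{equation}\label{7.4}
cn^{-2}(x'-x)^2\le V(x,x')\le Cn^{-2}(x'-x)^2 .
\end{equation}
In (\ref{7.3}) the middle terms add up to $\pm\int_0^{2\pi}\partial_2U_n(t,t)\,dt.$ They cancel when we add the identities for the two signs. Therefore
\begin{equation}\label{7.5}
24\,d_n=\inf_{m>n+1}\ \sum_\pm\ \min\sum_{i=0}^{m-1}\big(B(a_i)+V(a_i,a_{i+1})\big).
\end{equation}

Step 3. All terms in (\ref{7.5}) are nonnegative. For any sequence (\ref{7.2}), a maximum point of $B$ lies between $a_i$ and $a_{i+1}$ for some $i.$ Taylor's formula at that point and (\ref{7.4}) give
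$$
24\gamma_n\le B(a_i)+Cn^{-2}(a_{i+1}-a_i)^2\le C\big(B(a_i)+V(a_i,a_{i+1})\big).
$$
Hence $d_n\ge c\gamma_n.$

Sequences with equal steps show that $d_n\le C(m\gamma_n+1/m)$ for all $m>n+1.$ If $\gamma_n=0,$ let $m\to\infty.$ Otherwise take $m=\lceil\gamma_n^{-1/2}\rceil,$ which exceeds $n+1$ by (\ref{3.4}). This gives the upper bound.
\end{proof}

\begin{Theorem}\label{thm15}
Let two tables have the same marked length spectrum. If the boundary of one of them is $C^\infty,$ Gevrey of order $\nu,$ or analytic, then so is the boundary of the other.
\end{Theorem}

\begin{proof}
The tables have the same numbers $d_n.$ So their gaps satisfy $\gamma_n'\le C\sqrt{\gamma_n}$ and $\gamma_n\le C\sqrt{\gamma_n'}$ for large $n;$ the dilations that normalize the tables affect only $C.$ The rates of decay in Corollary~\ref{cor12}(b),(c) and in the last statement of Theorem~\ref{thm11} are preserved under taking square roots.
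\end{proof}

\subsection{The Dirichlet spectrum}

Let $\lambda_j$ be the Dirichlet eigenvalues of $D,$ and let $\sigma(t)=\sum_j\cos(t\sqrt{\lambda_j})$ be the wave trace. We need three known results. Part (a) below comes from the heat trace expansion \cite{Sm,Me,OPS}. Part (b) is the Poisson relation \cite{AM}. Part (c) is the Marvizi--Melrose parametrix \cite[Section 6]{MM}; see also \cite{HZ,Vi}.

\begin{Proposition}\label{prop16}
(a) The Dirichlet spectrum of a bounded plane domain with $C^\infty$ boundary determines its perimeter, its Euler characteristic, $\int\kappa^2ds$ and $\int(\kappa_s^2+c_*\kappa^4)\,ds,$ where $c_*$ is a universal real constant.

(b) For a table with $C^\infty$ boundary, the singular support of $\sigma$ in $(0,\ell)$ is contained in the closure of the set of lengths of periodic orbits.

(c) Let this table satisfy (NC), and let $n$ be large. Then in a neighborhood of $[\ell_n^-,\ell_n^+]$ the wave trace differs by a smooth function from
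$$
\mathrm{Re}\Big(\zeta_n\int_0^\infty\!\!\int_0^{2\pi}e^{i\xi(t-\Lambda_n(x))}\,\xi^{1/2}A_n(t,x,\xi)\,dx\,d\xi\Big).
$$
Here $\zeta_n$ is a constant of modulus $1,$ and $A_n$ is a classical symbol of order $0$ in $\xi,$ periodic in $x,$ with positive principal part.
\end{Proposition}

The next lemma is known in substance (see \cite{MM,HZ} and H.~Soga \cite{So}). We include a short proof, since the extrema of $\Lambda_n$ may be degenerate.

\begin{Lemma}\label{lem17}
Under the assumptions of Proposition~\ref{prop16}(c), both $\ell_n^-$ and $\ell_n^+$ belong to the singular support of $\sigma.$
\end{Lemma}

\begin{proof}
Let $T=\ell_n^\pm,$ and suppose that $\sigma$ is smooth near $T.$ Take a smooth function $\chi\ge0$ with $\chi(T)=1$ and sufficiently small support. Stationary phase in $(t,\xi)$ gives, as $\lambda\to+\infty,$
$$
\int e^{-i\lambda t}\chi(t)\sigma(t)\,dt=\pi\zeta_n\lambda^{1/2}\big(I(\lambda)+O(1/\lambda)\big),\qquad
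I(\lambda)=\int_0^{2\pi}e^{-i\lambda\Lambda_n(x)}f(x)\,dx,
$$
where $f\ge0$ is smooth, and $f>0$ wherever $\Lambda_n=T.$ The left side decays rapidly, so $I(\lambda)=O(1/\lambda).$ Hence, as $\varepsilon\downarrow0,$
$$
\int_0^{2\pi}\frac{\varepsilon f(x)\,dx}{\varepsilon^2+(T-\Lambda_n(x))^2}
=\mathrm{Re}\int_0^\infty e^{-\varepsilon\lambda+iT\lambda}I(\lambda)\,d\lambda=O\Big(\log\frac1\varepsilon\Big).
$$
But $T$ is an extreme value of $\Lambda_n.$ So $|T-\Lambda_n|\le\varepsilon$ on an interval of length $c\sqrt\varepsilon$ around a point where $\Lambda_n=T.$ The first integral is therefore at least $c\,\varepsilon^{-1/2},$ a contradiction.
\end{proof}

\begin{Theorem}\label{thm18}
Let $D$ and $D'$ be bounded plane domains with $C^\infty$ boundaries and the same Dirichlet spectrum.

(a) If both are tables satisfying (NC), then their length gaps coincide for large $n.$ In particular, for every subexponential weight, (A) holds for both or for neither.

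(b) If $D$ is an analytic table and $D'$ is a table satisfying (NC), then $\partial D'$ is analytic.

(c) There is an absolute constant $\delta>0$ such that, if $D$ is an analytic table with $\ell=2\pi$ and $\|\kappa-1\|_{H^1}\le\delta,$ then $D'$ is an analytic table.
\end{Theorem}

\begin{proof}
(a) The domains have the same perimeter $\ell$ and the same wave trace. Let $\Sigma$ be its singular support. Let $I_n=[\ell_n^-,\ell_n^+],$ and let $I_n'$ be the corresponding intervals for $D'.$ Without the normalization made in (\ref{1.3}), formula (\ref{3.4}) reads
\begin{equation}\label{7.6}
\ell_n^\pm=\ell-c_Dn^{-2}+O(n^{-4}),\qquad c_D>0 .
\end{equation}
So for large $n$ the interval $I_n$ has length $O(n^{-4})$ and lies at distance at least $cn^{-3}$ from all the others. Also $\ell_n^+<\ell$ for each $n.$ By (NC) and Proposition~\ref{prop16}(b), a left neighborhood of $\ell$ meets $\Sigma$ only inside intervals $I_n$ with large $n.$ By Lemma~\ref{lem17}, their endpoints belong to $\Sigma.$ The same is true for the intervals $I_n'.$

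For large $n$ the endpoints of $I_n'$ therefore lie in intervals $I_m$ with $m$ comparable to $n.$ They differ by $O(n^{-4}),$ so they lie in the same one, and $I_n'\subset I_m.$ By symmetry $I_m$ is contained in one of the intervals of $D',$ which must be $I_n'.$ Thus the two sequences of intervals coincide near $\ell,$ that is, $I_n'=I_{n+k}$ for a fixed $k.$ Comparing the terms of order $n^{-2}$ and $n^{-3}$ in (\ref{7.6}), we get $c_{D'}=c_D$ and $k=0.$ So the gaps coincide, and Theorem~\ref{thm11} gives the last assertion.

(b) By Lemma~\ref{lem19}(a), $D$ satisfies (NC). By (a) and Theorem~\ref{thm11}, the gaps of $D'$ decay exponentially, so $\partial D'$ is analytic.

(c) Let $\delta\le1;$ the constants below are absolute. By Proposition~\ref{prop16}(a), $D'$ is simply connected and has perimeter $2\pi.$ Write its curvature as $1+f.$ Then $f$ has mean zero, $\|f\|_{L^2}=\|\kappa-1\|_{L^2}\le\delta,$ and
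$$
\int f_s^2\,ds+c_*\int\big((1+f)^4-1\big)ds=O(\delta).
$$
Since $f$ has a zero, $\sup f^2\le2\delta\|f_s\|_{L^2}.$ Consequently
$$
\|f_s\|_{L^2}^2\le C\delta+C\int f^4ds\le C\delta+C\delta^3\|f_s\|_{L^2}.
$$
So $\|f_s\|_{L^2}\le C$ and $\sup f^2\le C\delta.$ For small $\delta,$ the domain $D'$ is thus a table with $\Theta\le1.1.$ It satisfies (NC) by Lemma~\ref{lem19}(b), and part (b) applies.
\end{proof}

\section{Comments}

1. The plan of Sections 3--6 is that of Djakov and Mityagin \cite{DM09}: a basic equation, estimates that are uniform in the weight, two--sided bounds for the gaps, and a splitting of $v$ into a head and a tail. The weight $\min(\omega,e^{\varepsilon|k|}),$ which keeps the head bounded, is due to J.~P\"oschel \cite{Po}.

Two things had to be changed. The resonant space is now infinite--dimensional, so the $2\times2$ matrix of the Hill problem becomes the function $w_n.$ Also, the unknown enters the argument of $v,$ so the contraction argument of \cite{DM09} in the space of potentials is not directly available. It is replaced by the truncation (\ref{4.1}) and by continuity in the parameter $\tau$ of (\ref{6.2}).

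\medskip
2. For first variations of a table, the link between orbits of type $(1,n)$ and the Fourier coefficients of order $mn$ in Lazutkin's parameter is known. It underlies \cite{ADK} and the work of J.~De Simoi, V.~Kaloshin and Q.~Wei \cite{DKW}. Formula (\ref{5.1}) concerns the table itself rather than a deformation, and its error is controlled in every weight.

Lemma~\ref{lem14} is a quantitative form, near the boundary, of a theorem of J.~Mather \cite{Ma}: the minimal average action is differentiable at a rational rotation number exactly when there is an invariant curve of periodic orbits with that rotation number. The use of heat invariants to keep an isospectral domain nearly circular follows \cite{HZ}.

\medskip
3. The implication $(B)\Rightarrow(A)$ can fail for exponential weights. For a noncircular ellipse, $\gamma_n=0$ for large $n$ by Poncelet's theorem. But $e^{-v}$ is a nonconstant elliptic function of $x,$ so $v$ is not entire.

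On the other hand, let $\beta\in(0,\infty)$ be the half--width of the largest strip to which $v$ extends holomorphically. Theorem~\ref{thm11} gives $\limsup n^{-1}\log\gamma_n\le-\beta.$ Equality holds if $v\in H^4(e^{\beta|k|}),$ for otherwise Proposition~\ref{prop10} with $\omega_0(k)=e^{\beta|k|}$ would enlarge the strip.

\medskip
4. Corollary~\ref{cor13} shows that every $C^6$ table which is rationally integrable in the sense of \cite{ADK} is analytic. It does not show that the table is an ellipse.

We also do not claim that the Dirichlet spectrum detects analyticity among all plane domains. Away from the disc, Theorem~\ref{thm18} assumes that $D'$ is a table satisfying (NC). That condition is used only to read $\ell_n^\pm$ from the wave trace, where other orbits might cancel their singularities. Theorems \ref{thm11} and \ref{thm15} do not need it.

\section{Appendix: the non--coincidence condition}

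The following facts go back to \cite{MM}. We prove them in the form used above.

\begin{Lemma}\label{lem19}
A table satisfies (NC) in each of the following cases:

(a) its boundary is analytic;

(b) $\Theta=\max\kappa/\min\kappa\le1.1.$
\end{Lemma}

\begin{proof}
Consider an orbit of type $(p,n)$ with $2\le p\le n-2$ and length less than $\ell.$

(a) Suppose that one of its steps $y_i$ is small. By Lemma~\ref{lem3}, all steps between $x_i$ and $x_i+4\pi$ are $O(y_i).$ They belong to one period because $p\ge2,$ and their chords have total length $2\ell-O(y_i)>\ell.$ This is impossible. Applying the same argument to the reversed orbit, we find $\varepsilon>0,$ depending only on the table, such that all steps lie in $[\varepsilon,2\pi-\varepsilon].$

So the chords are bounded from below, and $n$ is bounded from above. The lengths of the orbits in question are thus critical values of finitely many analytic functions, attained on compact subsets of their domains. There are only finitely many such values \cite{SS}, and (NC) follows.

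(b) We show that no such orbit exists. By (\ref{2.12}), the sums over a period satisfy $\sum\varphi_j=\pi p\ge2\pi$ and $\sum(\pi-\varphi_j)=\pi(n-p)\ge2\pi.$ If all $\varphi_j\le\pi/2,$ or all $\varphi_j\ge\pi/2,$ then the inequality $\sin\varphi\ge\frac2\pi\min(\varphi,\pi-\varphi)$ gives $\sum\sin\varphi_j\ge4.$

Otherwise $\pi/2$ lies between $\varphi_i$ and $\varphi_{i+1}$ for some $i.$ Then (\ref{2.12}) gives $|\cos\varphi_j|\le\Theta^2-1\le0.21$ for $i-1\le j\le i+2.$ Since $n\ge4,$ we get $\sum\sin\varphi_j\ge3.9.$

By Blaschke's rolling theorem, a disc of radius $1/\max\kappa$ that touches $\partial D$ from inside lies in $\overline D.$ So the $j$--th chord has length at least $2\sin\varphi_j/\max\kappa.$ In both cases the orbit has length at least $7.8/\max\kappa.$ But $\ell\le2\pi/\min\kappa<7/\max\kappa,$ a contradiction.
\end{proof}

\end{document}
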